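\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The intersection of nodal lines with arbitrary analytic curves on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a hyperbolic surface of finite area and let $\gamma$ be any analytic segment on $Y$. We prove that an $L^2$ eigenfunction of the Laplacian with eigenvalue $-1/4-\tau^2$ either vanishes on $\gamma$ or has $O(\tau)$ zeros there. Jung predicted this, and proved it for geodesic circles on compact surfaces and for closed horocycles. If $\gamma$ is not geodesic and has length $\ell$, the first alternative does not occur for large $\tau$, and there are at most $(\ell/\pi+o(1))\tau$ zeros. We also determine which segments are ``good'' in the sense of Toth and Zelditch. On the way we show that quantum limits have full support on every hyperbolic surface of finite area.
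\end{abstract}

\section{Introduction}
Let $Y=\Gamma\backslash\HH$ be a hyperbolic surface of finite area, where $\Gamma$ is a lattice in $G=PSL(2,\R)$, possibly with torsion. By an \emph{eigenfunction} we mean a real valued function $\phi$ with
\[
\triangle\phi=-(\tfrac14+\tau^2)\phi,\qquad \|\phi\|_{L^2(Y)}=1,\qquad \tau\geq1,
\]
and we write $N(\phi)$ for its nodal set. An \emph{analytic segment} is a unit speed curve $\gamma:[0,\ell]\to\HH$, real analytic on a neighborhood of $[0,\ell]$, which we regard as a curve on $Y$. Our bounds for $|N(\phi)\cap\gamma|$ are in fact bounds for the number of zeros of $\phi\circ\gamma$, counted with multiplicity.

Jung \cite{J} put forward the expectation that $|N(\phi)\cap\gamma|\ll_{Y,\gamma}\tau$ whenever $\phi$ does not vanish on $\gamma$. He proved it when $Y$ is compact and $\gamma$ is a geodesic circle, and when $\gamma$ is a closed horocycle. Our main result is that it always holds.

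\begin{thm}\label{main}
Let $Y$ be a hyperbolic surface of finite area and let $\gamma$ be an analytic segment. Every eigenfunction $\phi$ which does not vanish identically on $\gamma$ satisfies
\[
|N(\phi)\cap\gamma|\ll_{Y,\gamma}\tau .
\]
\end{thm}

Following \cite{TZ1}, call $\gamma$ \emph{good} if there is a $B$ such that $\|\phi\|_{L^2(\gamma)}\geq e^{-B\tau}$ for all eigenfunctions with $\tau$ large. Curved segments are more than good, and for them the leading constant depends only on the length.

\begin{thm}\label{curved}
If $\gamma$ is not a geodesic segment, then as $\tau\to\infty$,
\[
\|\phi\|_{L^2(\gamma)}\geq e^{-o(\tau)}\qquad\text{and}\qquad
|N(\phi)\cap\gamma|\leq\Big(\frac{\ell}{\pi}+o(1)\Big)\tau .
\]
\end{thm}

\begin{thm}\label{geodesic}
Let $\gamma$ be a geodesic segment, let $\sigma$ be the reflection of $\HH$ which fixes it, and let $\Lambda=\langle\Gamma,\sigma\rangle$.
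\begin{itemize}
\item[-] If $\Lambda$ is not discrete, then $\gamma$ is good.
\item[-] If $\Lambda$ is discrete, then either $\gamma$ is good or eigenfunctions with arbitrarily large $\tau$ vanish on $\gamma$. For compact $Y$ the latter holds.
\end{itemize}
\end{thm}

We make three remarks on the scope of these statements.
\begin{enumerate}
\item The order $\tau$ is the correct one on average. On a compact surface $N(\phi)$ has length $\gg\tau$ \cite{DF}, so by Poincar\'e's formula it meets a random congruent copy of $\gamma$ in $\gg\tau$ points on average. The constant $\ell/\pi$ is exact for the complex zeros near $\gamma$ (see Section \ref{sec:curved}). We prove no lower bound for the real zeros on a fixed segment, and no explicit constant for geodesics.
\item The results are not local. Counterexamples on a cylinder of infinite area are given in \cite{J}.
\item Theorem \ref{curved} fails on general analytic surfaces. Wu and Xiao \cite{WX} construct analytic tori on which infinitely many eigenfunctions vanish on one non-geodesic curve.
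\end{enumerate}

Several related results are known. Bourgain and Rudnick \cite{BR1,BR2} treated curved arcs on the flat torus, and asked which curves can lie in infinitely many nodal sets. Ghosh, Reznikov and Sarnak \cite{GRS} proved much stronger restriction bounds for Hecke--Maass forms on special curves of the modular surface. El-Hajj and Toth \cite{ET} showed that strictly convex curves in plane domains are good for quantum ergodic sequences, and Galkowski and Zelditch \cite{GZ} bounded Cauchy data from below in negative curvature. Toth and Zelditch \cite{TZ2} obtained the bound $O(\tau)$ for curves satisfying an asymmetry and a flow-out condition, along subsequences of density close to one. They posed the problem of describing the curves which are not good. Theorems \ref{curved} and \ref{geodesic} solve it for hyperbolic surfaces, with no exceptional subsequence and no arithmetic hypothesis.

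The global input to our proof is a microlocal form (Theorem \ref{support}) of the following estimate.

\begin{thm}\label{mass}
For every nonempty open $\Omega\subset Y$ we have $\|\phi\|_{L^2(\Omega)}\gg_{Y,\Omega}1$.
\end{thm}

For compact $Y$ this is due to Dyatlov and Jin \cite{DJ}. Their proof rests on the fractal uncertainty principle \cite{BD}, whose porosity hypothesis is lost in the presence of cusps. We replace it by Beurling's gap theorem, applied to the joint law of two points of a geodesic at distance $\log2\tau$. The use of quasi-analyticity here is an idea of \cite{BD}. The comparison of two such times goes back to \cite{FN,AN}; see also \cite{Han}. This argument leaves one possibility, that all the mass escapes to the cusps, and Section \ref{sec:cusp} excludes it. Escape of mass was ruled out for Hecke--Maass forms in \cite{So}. For general surfaces it is the subject of the recent preprint of Cohen, Li and Tao \cite{CLT}; see also \cite{CD}. We do not use these works, and we claim no priority for the fact that not all the mass escapes.

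To pass from open sets to a curved segment we complexify, as in \cite{TZ1,Ze2,BR1,ET}. At a real point of $\gamma$, a wave and its mirror image can cancel. At a generic complex point only one of the two is compatible with the growth of $\phi$, so there is no cancellation (Lemma \ref{trace}). For a geodesic segment we use reflection, as Judge and Mondal \cite{JM} do in the case of exact vanishing. We make this quantitative by a contraction argument of Zassenhaus and Solovay--Kitaev type.

\section{Principal series and special functions}
Let $n(x)$, $a(r)$ and $\bar n(y)$ be the elements of $G$ which send $z$ to $z+x$, $rz$ and $z/(1+yz)$, and let $K$ be the stabilizer of $i$. Then
\begin{equation}\label{comm}
n(x)a(r)=a(r)n(x/r),\qquad \bar n(y)a(r)=a(r)\bar n(ry).
\end{equation}
In the coordinates $g=n(\xi)a(r)\bar n(y)$, Haar measure is a multiple of $r^{-2}d\xi\,dr\,dy$. We write $\hat v(k)=\int v(x)e^{-ikx}dx$.

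Put $s=\frac12+i\tau$. The principal series is the unitary action
\[
(g\cdot v)(x)=|(g^{-1})'(x)|^{s}\,v(g^{-1}x)
\]
on $L^2(\R)$. Thus $n(x)$ acts by translation, $a(r)$ acts by dilation up to a scalar, and
\begin{equation}\label{nbar}
(\bar n(y)\cdot v)(x)=|1-yx|^{-1-2i\tau}\,v\Big(\frac{x}{1-yx}\Big).
\end{equation}
For fixed $k$ and $\tau\to\infty$, the operator $\bar n(k/2\tau)$ therefore converges strongly to multiplication by $e^{ikx}$. The vectors
\[
e_m=\pi^{-1/2}(1+x^2)^{-s}\Big(\frac{1+ix}{1-ix}\Big)^m,\qquad m\in\Z,
\]
form an orthonormal basis. The generator $W=(1+x^2)\partial_x+2sx$ of $K$ and the raising and lowering operators $E^\pm$, which are complex conjugate elements of the complexified Lie algebra, act by
\[
We_m=2im\,e_m,\qquad E^\pm e_m=(s\pm m)e_{m\pm1}.
\]

Fix $\eta=400^{-40}$ and a unit vector $\chi\in C_c^\infty(-\eta,\eta)$. Fix also $\kappa\in C_c^\infty(\frac12,2)$ with $0\leq\kappa\leq1$ and $\kappa=1$ near $1$. Implied constants may depend on these choices and on $Y$. For $1\leq|k|\leq\tau$ put
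\[
\chi_k=\bar n(k/2\tau)\cdot\chi,\qquad w_k(t)=\Big(\frac{|k|}{2\pi}\Big)^{1/2}\hat\chi_k(kt),\qquad \beta_k=\frac1{|k|}+\frac{|k|}{\tau}.
\]

\begin{lem}\label{packet}
The function $\chi_k$ is supported in $[-2\eta,2\eta]$, and
\[
\kappa_k(u):=\int_\R\kappa(u/t)|w_k(t)|^2\frac{dt}{|t|}=\kappa(u)+O\big(\beta_k(1+|u|)^{-2}\big).
\]
\end{lem}
\begin{proof}
The support is read off from (\ref{nbar}), and $\int|w_k|^2=1$. The phase in (\ref{nbar}) has derivative $k/(1-kx/2\tau)$. Hence
\[
\int(t-1)^2|w_k(t)|^2dt=k^{-2}\|\chi_k'-ik\chi_k\|^2\ll\beta_k^2 .
\]
For $|t-1|\geq\frac12$, one integration by parts gives $|w_k(t)|^2\ll|k|^{-1}(1+|t|)^{-2}$. For $|t-1|\leq\frac12$, the difference $\kappa(u/t)/t-\kappa(u)$ is $O(|t-1|)$ and vanishes unless $|u|\leq3$. The claim follows.
\end{proof}

\begin{lem}\label{bessel}
Let $\tilde K_{i\tau}=K_{i\tau}/|\Gamma(s)|$. The integral $\int_x^\infty\tilde K_{i\tau}(y)^2\,dy/y$ is $\ll\tau^{-1}(1+\log^+(\tau/x))$ for $x>0$, and is $\ll e^{-x}$ for $x\geq2\pi\tau$.
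\end{lem}
\begin{proof}
Use the standard facts $\tilde K_{i\tau}(y)\ll\tau^{-1/2}$ for $y\leq\tau/2$ (see \cite{BST}), $\int_0^\infty\tilde K_{i\tau}(y)^2dy=\pi/4$, and $|K_{i\tau}|\leq K_0$.
\end{proof}

\begin{lem}[Beurling]\label{gap}
Let $f$ be a tempered distribution which vanishes on the sets $x_0+r_iI$, where $I$ is an open interval and $r_i\to\infty$. If $\hat f$ vanishes on an open interval, then $f=0$.
\end{lem}
\begin{proof}
Beurling's gap theorem \cite[VII.A.2]{Ko} concerns a finite complex measure vanishing on intervals $(a_i,b_i)$ with $0<a_1<b_1<a_2<\cdots$ and $\sum(b_i-a_i)^2/a_i^2=\infty$. It states that the measure is zero if its Fourier transform vanishes on an interval.

Suppose $f\neq0$. For a smooth probability density $\varrho$ supported close enough to $0$, the function $(f*\varrho)\hat\varrho$ is integrable and nonzero, since $\hat\varrho$ is analytic. It and its Fourier transform keep the given gaps, slightly shortened. After shrinking $I$, thinning out the $r_i$ and possibly reflecting, we contradict the gap theorem.
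\end{proof}

\section{Analysis on hyperbolic surfaces}
In this section $\phi$ runs through a sequence of eigenfunctions with $\tau\to\infty$. We suppress the index and pass to subsequences freely.

\subsection{Microlocal lift}
Let $X=\Gamma\backslash G$, with Haar measure normalized so that $L^2(Y)\subset L^2(X)$ isometrically. There is an isometry $J:L^2(\R)\to L^2(X)$ with
\[
Je_0=\phi,\qquad J(h\cdot v)(g)=Jv(gh)
\]
(see \cite[Chapter 2]{Bu}).

If $Y$ is compact, put $\overline X=X$. Otherwise we compactify $X$ as follows. Each cusp $p\in\partial\HH$ can be written $p=g_p\infty$, where $g_pn(1)g_p^{-1}$ generates the stabilizer of $p$ in $\Gamma$. The \emph{standard horoballs} $g_p\{\im z>1\}$ are pairwise disjoint by Shimizu's lemma. Put $\hgt(z)=\im g_p^{-1}z$ in such a horoball and $\hgt(z)=1$ elsewhere, so that $\log\hgt$ is $1$-Lipschitz. For $g\in G$ put $\hgt(g)=\hgt(gi)$, and if $gi$ lies in the standard horoball at $p$, put
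\[
\omega(g)=g^{-1}p\in\R\cup\{\infty\}.
\]
Both functions descend to $X$. Let $\overline X$ be the union of $X$ and one circle $\R\cup\{\infty\}$, where a sequence in $X$ tends to a point $q$ of the circle if $\hgt\to\infty$ and $\omega\to q$. On the circle we set $\hgt=\infty$ and $\omega(q)=q$. Then $\overline X$ is compact and metrizable, and the right action of $G$ extends continuously by $qh=h^{-1}q$.

We denote the points $0$ and $\infty$ of the circle by $\sa$ and $\sd$. They represent geodesics ascending and descending a cusp. Note that $\sa$ is fixed by every $\bar n(y)$, and $\sd$ by every $n(x)$.

Call a sequence of unit vectors $v\in L^2(\R)$ \emph{concentrated} if
\[
\int\min(1,x^2)|v|^2dx\to0\qquad\text{and}\qquad\|Wv\|=o(\tau).
\]
For instance, $a(\delta)\cdot\chi$ is concentrated if $\delta\to0$ and $\tau\delta\to\infty$. The next lemma is a form of Zelditch's microlocal lift \cite{Ze1}.

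\begin{lem}\label{lift}
Along a subsequence, there is a probability measure $\mu$ on $\overline X$ such that $|Jv|^2dg\to\mu$ for every concentrated sequence $v$. It is invariant under all $a(r)$, and $\int b\,\phi^2dg\to\int b\,d\mu$ for every $K$-invariant $b\in C(\overline X)$.
\end{lem}
\begin{proof}
Let $b$ be a smooth vector of $C(\overline X)$ which transforms under $K$ like $e_l$. Such functions span a dense subspace. Put $q_m=\int b\,Je_m\,\overline{Je_{m+l}}\,dg$; all other matrix entries of $b$ vanish. Expanding $\int E^+(b\,Je_m\,\overline{Je_{m+l+1}})\,dg=0$ gives
\[
(s+m)q_{m+1}-(s+m+l)q_m=O_b(1).
\]
Hence $q_m=q_0+O_b(|m|/\tau)$. For a unit vector $v$ it follows that
\[
\int b\,|Jv|^2dg=q_0\int\Big(\frac{1+ix}{1-ix}\Big)^l|v|^2dx+O_b\Big(\frac{\|Wv\|}{\tau}\Big),
\]
and this is $q_0+o(1)$ if $v$ is concentrated. So a weak limit $\mu$ for one concentrated sequence serves for all of them. Comparing $a(\delta)\cdot\chi$ with $a(r\delta)\cdot\chi$ gives the invariance. If $l=0$, then $q_0=\int b\,\phi^2dg$.
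\end{proof}

\begin{thm}\label{support}
Every such $\mu$ gives positive mass to every nonempty open subset of $X$.
\end{thm}

This implies Theorem \ref{mass}, because the eigenfunctions with bounded $\tau$ span a finite-dimensional space of analytic functions. The proof occupies the rest of the section.

\subsection{Gaps in the support}
By separability we may assume that the limits
\[
\int F\,d\nu_{u,v}=\lim\int_XF\big(g,\,ga(2\tau)\big)\,Ju(g)\,\overline{Jv(g)}\,dg
\]
exist for all fixed $u,v\in L^2(\R)$ and $F\in C(\overline X^2)$. They define complex measures $\nu_{u,v}$ on $\overline X^2$, whose points we write as $(z_+,z_-)$.

\begin{lem}\label{marginal}
For $u\in L^2(\R)$ and $b\in C(\overline X)$,
\begin{align*}
\int b(z_+)\,d\nu_{u,u}&=\iint b(zn(-x))\,|u(x)|^2\,dx\,d\mu(z),\\
\int b(z_-)\,d\nu_{u,u}&=\iint b(z\bar n(-k))\,|\hat u(k)|^2\,\frac{dk}{2\pi}\,d\mu(z).
\end{align*}
\end{lem}
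\begin{proof}
Define operators $Q_b^\pm$, of norm at most $\|b\|_\infty$, by $\langle Q_b^\pm u,v\rangle=\int b(z_\pm)\,d\nu_{u,v}$.

The element $\bar n(k/2\tau)$ tends to the identity in $G$, while its action on $L^2(\R)$ tends to multiplication by $e^{ikx}$. So $Q_b^+$ commutes with every $e^{ikx}$, and is multiplication by a bounded function $m_b$. Equivariance under $n(x)$ gives $m_b(\cdot+x)=m_{b(\cdot\,n(-x))}$. In particular $m_b$ is continuous. Testing on $a(\delta)\cdot\chi$, with $\delta\to0$ slowly, gives $m_b(0)=\int b\,d\mu$ by Lemma \ref{lift}. This proves the first formula.

By (\ref{comm}), multiplying $g$ on the right by $n(x)$ or by $\bar n(k/2\tau)$ multiplies $ga(2\tau)$ by $n(x/2\tau)$ or by $\bar n(k)$. So $Q_b^-$ commutes with translations. It is a Fourier multiplier $m_b^-$, and $m_b^-(\cdot+k)=m^-_{b(\cdot\,\bar n(-k))}$. Finally,
\[
\int b(ga(2\tau))\,|J(a(r)\cdot\chi)(g)|^2dg=\int b\,|J(a(r/2\tau)\cdot\chi)|^2dg .
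\]
Letting $r\to\infty$ slowly gives $m_b^-(0)=\int b\,d\mu$.
\end{proof}

Write $\nu=\nu_{\chi,\chi}$. This is a probability measure.

\begin{lem}\label{dichotomy}
Suppose that $O=X\setminus\supp\mu$ is nonempty. Then $Y$ is noncompact, and
\begin{equation}\label{escape}
\mu(\{\sa,\sd\})=1,\qquad \nu(\{(\sd,\sa)\})=0 .
\end{equation}
\end{lem}
\begin{proof}
The set $\Sigma=(X\setminus O)\cup\{\sa,\sd\}$ has full $\mu$-measure, since $\sa$ and $\sd$ are the only recurrent points of the circle. (For compact $Y$, omit $\sa$ and $\sd$ throughout.)

By the Cauchy--Schwarz inequality, $\nu_{u,\chi}=(Du)\,\nu$ for a linear map $D:L^2(\R)\to L^2(\nu)$ with
\begin{equation}\label{CS}
|Du|^2\nu\leq\nu_{u,u},\qquad D\chi=1 .
\end{equation}
Let $h_0,h_1,\dots$ be the Hermite functions. For $\nu$-almost every $\zeta=(z_+,z_-)$ we have $\sum(1+m)^{-2}|Dh_m(\zeta)|^2<\infty$, and then
\[
f_\zeta(u)=\sum_m\langle u,h_m\rangle\,Dh_m(\zeta)
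\]
is a tempered distribution. For each Schwartz function $u$ we have $f_\zeta(u)=Du(\zeta)$ almost everywhere. Taking $u=\chi$ shows that $f_\zeta\neq0$ almost everywhere.

If $u$ is supported in an interval $I$, then by Lemma \ref{marginal} the measure $\nu_{u,u}$ vanishes on $\{\zeta: z_+n(I)\cap\Sigma=\emptyset\}$. The same holds for $\hat u$ and $z_-\bar n(I)$. Apply (\ref{CS}) to all rational intervals and to countable dense families of test functions. For almost every $\zeta$ and all open intervals $I$ we get:
\begin{itemize}
\item[-] if $z_+n(I)$ misses $\Sigma$, then $f_\zeta$ vanishes on $I$;
\item[-] if $z_-\bar n(I)$ misses $\Sigma$, then $\hat f_\zeta$ vanishes on $-I$.
\end{itemize}

By Poincar\'e recurrence, $\mu$-almost every $z\in X$ is recurrent under $a(r)$ both as $r\to0$ and as $r\to\infty$. The two horocycles through such a $z$ are not closed, so they are dense \cite{He} and meet $O$. Take a compact interval $I$ with $zn(I)\subset O$, and take $r_i\to\infty$ with $za(r_i)\to z$. For large $i$,
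\[
zn(r_iI)=za(r_i)\,n(I)\,a(r_i)^{-1}\subset O,
\]
because $O$ is open and invariant under $a(r)$. By Lemma \ref{marginal}, almost every $z_+\in X$ has the form $zn(x)$ with such a $z$. Hence $f_\zeta$ has gaps as in Lemma \ref{gap}. The same is true if $z_+\neq\sd$ lies on the circle, since then $z_+n(x)\in\Sigma$ for only one $x$. In the same way, $\hat f_\zeta$ vanishes on an interval for almost every $\zeta$ with $z_-\neq\sa$.

By Lemma \ref{gap}, almost every $\zeta$ therefore has $z_+=\sd$ or $z_-=\sa$. This is absurd if $Y$ is compact. Otherwise Lemma \ref{marginal} gives
\[
1=\mu(\{\sd\})+\mu(\{\sa\})-\nu(\{(\sd,\sa)\}),
\]
and (\ref{escape}) follows.
\end{proof}

\subsection{Noncompact surface and escape of mass}\label{sec:cusp}
We now assume (\ref{escape}) and derive a contradiction. We shall find that a block of Fourier coefficients of $\phi$ gives a trigonometric polynomial concentrated on a very sparse set. Its twist by $n^{2i\tau}$ must then be spread out, and this puts mass back into a compact set.

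Since $\mu(X)=0$, we may conjugate $\Gamma$ so that $\infty$ is a cusp with stabilizer generated by $n(1)$, and so that for some $c_0>0$ and every $y_0$,
\begin{equation}\label{cuspmass}
\liminf\int_{y_0}^\infty\!\!\int_0^1\phi^2\,\frac{dx\,dy}{y^2}\geq c_0 .
\end{equation}
The function $\phi$ is a cusp form. By uniqueness of Whittaker functionals \cite[\S2.8]{Bu}, there are coefficients $c(n)$ such that
\begin{equation}\label{fourier}
Jv(n(\xi)a(r))=\tau^{1/2}r^{1/2-i\tau}\sum_{n\neq0}c(n)\,\hat v(2\pi nr)\,e^{-2\pi in\xi}
\end{equation}
for smooth vectors $v$. For $v=e_0$ we have $\hat v(k)=2\Gamma(s)^{-1}|k/2|^{i\tau}K_{i\tau}(|k|)$, and (\ref{fourier}) is the usual expansion of $\phi$. The reality of $\phi$ and the standard mean square bound (\cite[Theorem 3.2]{Iw}, see also \cite{J}) give
\begin{equation}\label{coeff}
\overline{c(-n)}=\epsilon_\tau|n|^{2i\tau}c(n)\quad\text{with }|\epsilon_\tau|=1,\qquad\sum_{|n|\leq x}|c(n)|^2\ll1+\frac x\tau .
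\end{equation}

For real $M$ and $k$ of the same sign, with $1\leq|k|\leq\tau$, define functions on $\R/\Z$ by
\[
T_M(\xi)=\sum_nc(n)\kappa(n/M)e^{-2\pi in\xi},\qquad f_{M,k}(\xi)=\sum_nc(n)w_k(n/M)e^{-2\pi in\xi}.
\]
By (\ref{fourier}) with $v=\chi_k$, in the coordinates
\begin{equation}\label{coords}
g=g(\xi,M,k)=n(\xi)\,a\Big(\frac{k}{2\pi M}\Big)\,\bar n\Big(\frac k{2\tau}\Big)
\end{equation}
we have, with a fixed constant $C$,
\begin{equation}\label{density}
|J\chi(g)|^2dg=C\,|f_{M,k}(\xi)|^2\,d\xi\,\frac{dM}{|M|}\,\frac{dk}{|k|}.
\end{equation}

\begin{lem}\label{compare}
Let $r=k/2\pi M$. Let $S\subset\R/\Z$ be measurable, and let $S'$ be its closed $4\eta r$-neighborhood. Then
\[
\int_S|T_M|^2\ll\int_{\frac12\leq\frac{M'}M\leq2}\int_{S'}|f_{M',k}|^2\,d\xi\,\frac{dM'}{|M'|}+\beta_k^2\,\mathcal E(M),
\]
where $\mathcal E(M)=\sum_n|c(n)|^2(1+|n/M|)^{-4}$.
\end{lem}
\begin{proof}
Let $A_{M'}$ be the operator which multiplies $e^{-2\pi in\xi}$ by $\overline{w_k(n/M')}$. To a family of functions $(F_{M'})$ associate the function
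\[
\int\kappa(M'/M)\,A_{M'}F_{M'}\,\frac{dM'}{|M'|}.
\]
Apply the Cauchy--Schwarz inequality to each Fourier coefficient and use $\kappa_k\ll1$. This shows that its squared norm is $\ll\int\kappa(M'/M)\|F_{M'}\|^2dM'/|M'|$.

For $F_{M'}=f_{M',k}$ the associated function has coefficients $c(n)\kappa_k(n/M)$. By Lemma \ref{packet} it differs from $T_M$ by $O(\beta_k\mathcal E(M)^{1/2})$ in $L^2$. Each $A_{M'}$ that occurs is a convolution with a kernel supported in $[-4\eta r,4\eta r]$. So the values on $S$ do not change when $f_{M',k}$ is replaced by $\mathbf 1_{S'}f_{M',k}$.
\end{proof}

We apply this lemma to two families of periodic sets. Let $\mathcal P(r)\subset\R$ be the set of base points of the standard horoballs of finite Euclidean diameter at least $r$. Since the horoballs are disjoint, $\mathcal P(r)$ is $r$-separated, and it is empty for $r>1$. The first family is
\[
\mathfrak M(r)=\{\xi:\ \operatorname{dist}(\xi,\mathcal P(r/4))\leq10\eta r\}.
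\]
The second is defined for $0<r\leq1$ by
\[
\mathfrak G(r)=\{\xi:\ \hgt(\xi+irt)\leq C_0t^{1/2}\text{ for }1\leq t\leq1/r\},
\]
and $\mathfrak G^+(r)$ denotes its closed $r$-neighborhood.

We fix $C_0$ so large that $\mathfrak G(r)$ always has measure at least $\frac12$ in $\R/\Z$. To see that this is possible, let $y\leq1\leq h$. In a standard horoball of diameter $d$, the region $\hgt>h$ meets the line $\im z=y$ only if $d>yh$, and then in length at most $2(yd/h)^{1/2}$. Modulo $1$ there are at most $1/d$ such horoballs of diameter at least $d$. Summing dyadically in $d$, we find that $\{\xi:\hgt(\xi+iy)>h\}$ has measure $O(1/h)$. Summing dyadically in $t$, we find that the complement of $\mathfrak G(r)$ has measure $O(1/C_0)$.

For $M>0$ write $H=\log(\tau/M)$.

\begin{lem}\label{select}
Let $\varepsilon>0$. Take $L$ large, then $H_0$ large, and then $\tau$ large. There is an $M\geq1$ with $H\geq H_0$ and $I_1(M)+I_2(M)<\varepsilon H\|T_M\|^2$, where
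\begin{align*}
I_1(M)&=\int_{1/2\pi M}^{e^H/2\pi M}\int_{(\R/\Z)\setminus\mathfrak M(r)}|T_M|^2\,d\xi\,\frac{dr}r,\\
I_2(M)&=\int_{\substack{e^{-H/20}\leq r\leq1\\ 2\pi Mr\geq L}}\ \int_{\mathfrak G^+(r)}|T_{-M}|^2\,d\xi\,\frac{dr}r .
\end{align*}
\end{lem}
\begin{proof}
Implied constants in this proof do not depend on $L$ or $H_0$. Put $M_0=e^{-H_0}\tau$. By (\ref{cuspmass}) with $y_0=e^{H_0}$, Parseval's formula, Lemma \ref{bessel} and (\ref{coeff}),
\[
1\ll\sum_{1\leq n\leq M_0}|c(n)|^2\log\frac\tau n\ll\int_1^{M_0}H\|T_M\|^2\frac{dM}M=:\mathcal I .
\]
It suffices to prove that
\begin{equation}\label{average}
\int_1^{M_0}\big(I_1(M)+I_2(M)\big)\frac{dM}M\ll\Big(\frac1{L^2}+\frac{\log L}{H_0}+o(1)\Big)\mathcal I .
\end{equation}
From the previous display and (\ref{coeff}) we get $\int_1^{M_0}\mathcal E(M)\,dM/M\ll\mathcal I$. We use Lemma \ref{compare} only for $L\leq|k|\leq\tau/L$, and on this range $\int\beta_k^2\,dk/|k|\ll L^{-2}$. So its error terms contribute $O(L^{-2}\mathcal I)$, and it remains to bound its main terms.

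\emph{The integral $I_1$.} Put $k=2\pi Mr\in[1,e^H]$. The ranges $k<L$ and $k>e^H/L$ contribute at most $2\mathcal I\log L/H_0$. In the remaining range apply Lemma \ref{compare}, and let $g=g(\xi,M',k)$ be a point occurring in the main term. By (\ref{comm}), $ga(2\tau)=n(\xi)a(\tau k/\pi M')\bar n(k)$. Hence
\[
\im\big(ga(2\tau)i\big)=\frac{\tau k}{\pi M'(1+k^2)}\geq\frac L{4\pi}\geq2,\qquad|\omega(ga(2\tau))|=\frac1k\leq\frac1L .
\]
In particular these points $g$, with $\xi$ taken modulo $1$, inject into $X$.

Moreover $g$ lies outside the open set $U=\{\hgt>1,\ |\omega|<\eta\}\subset\overline X$. Indeed, otherwise $gi$ would lie in a standard horoball based at $g(\omega(g))$. This point is within $4\eta r$ of $\xi$, and the horoball has diameter at least $\im gi\geq r/4$. But $\operatorname{dist}(\xi,\mathcal P(r/4))\geq6\eta r$.

By (\ref{density}), the main terms are therefore $O(\nu(Z)+o(1))$, where $Z$ is the closed set
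\[
Z=\{z_+\notin U,\ \hgt(z_-)\geq2,\ |\omega(z_-)|\leq1/L\}.
\]
We have $\omega(\sa n(-x))=x$ and $\omega(\sd\bar n(-k))=1/k$. By Lemma \ref{marginal} and (\ref{escape}), almost every point of $Z$ has $z_+=\sd$, and hence $z_-\neq\sa$. Thus $\nu(Z)\leq\int_{|k|\geq L}|\hat\chi|^2dk\ll L^{-2}$.

\emph{The integral $I_2$.} Apply Lemma \ref{compare} to $-M$ and $k=-2\pi Mr$. Let $g=g(\xi,M',k)$, with $0\leq\xi<1$, occur in the main term, and put $y=|k|/2\tau$. Then
\begin{equation}\label{ysmall}
y=\pi re^{-H}\leq\pi e^{-H_0/2}r^2 .
\end{equation}
There is a $\xi_0\in\mathfrak G(r)$ with $\xi=\xi_0+O(r)$. For $1\leq t\leq1/y$, the point $ga(t)i$ is at bounded distance from $\xi_0+irt$, by (\ref{comm}). So $h(t)=\hgt(ga(t))$, which depends only on $\Gamma g$, satisfies
\[
h(t)\ll t^{1/2}\quad(1\leq t\leq1/r),\qquad h(t)\asymp rt\quad(1/r\leq t\leq1/y).
\]
Taking $t=1$ shows that $\Gamma g$ lies in a fixed compact subset of $X$.

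We claim that the map $g\mapsto\Gamma g$ has bounded multiplicity on these points. Let $g$ and $g'$ have the same image, with parameters $r\geq r'$. If $1/y\leq1/r'$, then $r/y\ll h(1/y)\ll y^{-1/2}$, which contradicts (\ref{ysmall}) for large $H_0$. So $1/r\leq1/r'\leq1/y$, and $r/r'\asymp h(1/r')\asymp1$. Thus all preimages of $\Gamma g$ have comparable parameters, and right multiplication by $a(1/r)$ takes them into a fixed compact subset of $G$. The claim follows from the discreteness of $\Gamma$.

By (\ref{density}), the main terms are bounded by a constant times the integral of $|J\chi|^2$ over a fixed compact set. This is $o(1)$ by Lemma \ref{marginal}, since $\mu(X)=0$. We have proved (\ref{average}).
\end{proof}

Fix $\varepsilon$ by $2\sqrt\varepsilon\log(1/\eta)=\frac1{40}$, so that $\varepsilon^{1/4}<\frac1{100}$, and take $M$ from Lemma \ref{select}. Let $\mathfrak S\subset\R$ be the periodic set of those $\xi$ for which
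\[
\{r\in[1/2\pi M,\ e^H/2\pi M]:\ \xi\notin\mathfrak M(r)\}
\]
has measure at most $\sqrt\varepsilon H$ with respect to $dr/r$. By Chebyshev's inequality, $T'=\mathbf 1_{\mathfrak S}T_M$ satisfies
\begin{equation}\label{cheb}
\|T_M-T'\|\leq\tfrac1{100}\|T_M\| .
\end{equation}
Since $T_M\neq0$, the set $\mathfrak S$ is nonempty. As $\mathfrak M(r)=\emptyset$ for $r>4$, this forces $8\pi M\geq e^{H/2}$. So for large $H_0$ the condition $2\pi Mr\geq L$ in $I_2(M)$ is automatic.

The following count is of the kind used in \cite{ELMV} to bound entropy in the cusp.

\begin{lem}\label{sparse}
Every interval of length $e^H/M$ meets $\mathfrak S$ in measure $O(e^{H/20}/M)$.
\end{lem}
\begin{proof}
Put $r_i=\eta^ie^H/2\pi M$ and $p=\lfloor H/\log(1/\eta)\rfloor$. Call an index $0\leq i<p$ exceptional for $\xi$ if $\xi\notin\mathfrak M(r)$ for all $r\in[r_i/2,r_i]$. A point of $\mathfrak S$ has at most $2\sqrt\varepsilon H$ exceptional indices. Fix the set of these indices, in one of at most $2^p$ ways.

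If $i$ is not exceptional, then $\xi$ is within $10r_{i+1}$ of $\mathcal P(r_i/8)$. Inside an interval of length $r_i$, such points are covered by $200$ intervals of length $r_{i+1}$. If $i$ is exceptional, we use $1/\eta$ intervals. So the part of $\mathfrak S$ in an interval of length $r_0$ is covered by at most $400^p\eta^{-2\sqrt\varepsilon H}\leq e^{H/20}$ intervals of length $r_p\ll1/M$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{support}]
Take $\tilde\kappa\in C_c^\infty(\frac14,4)$ with $0\leq\tilde\kappa\leq1$ and $\tilde\kappa=1$ on $[\frac12,2]$. Let $A$ be the contraction which multiplies $e^{-2\pi in\xi}$ by $\tilde\kappa(n/M)|n|^{2i\tau}$. By (\ref{coeff}), $|T_{-M}|=|AT_M|$.

For an integer $q\neq0$, Parseval's formula gives
\[
\int_0^1e^{2\pi iq\xi}|AT'|^2d\xi=\int_0^1\!\!\int_\R\mathcal K_q(\xi-\xi')\,e^{2\pi iq\xi'}T'(\xi')\,\overline{T'(\xi)}\,d\xi'\,d\xi,
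\]
where
\[
\mathcal K_q(x)=M\int\tilde\kappa(t)\,\tilde\kappa\Big(t+\frac qM\Big)\,e^{i\Theta(t)-2\pi iMxt}\,dt,\qquad\Theta(t)=2\tau\log\frac{t+q/M}{t}.
\]
On the support of the integrand, each derivative of $\Theta$ is $O(|q|e^H)$, and $|\Theta''|\asymp|q|e^H$. By van der Corput's lemma, $\mathcal K_q(x)\ll M(|q|e^H)^{-1/2}$. When $M|x|$ exceeds a large multiple of $|q|e^H$, integration by parts gives $\mathcal K_q(x)\ll M(M|x|)^{-2}$. Since $T'$ is supported on $\mathfrak S$, Schur's test and Lemma \ref{sparse} yield
\[
\int_0^1e^{2\pi iq\xi}|AT'|^2d\xi\ll|q|^{1/2}e^{-9H/20}\|T_M\|^2 .
\]

Let $e^{-H/20}\leq r\leq1$, and let $b$ be $\mathbf 1_{\mathfrak G(r)}$ mollified at scale $r$. Then $0\leq b\leq\mathbf 1_{\mathfrak G^+(r)}$, the mean of $b$ is at least $\frac12$, and its $q$-th Fourier coefficient is $O((1+r|q|)^{-2})$. Hence
\[
\int_0^1b\,|AT'|^2d\xi\geq\tfrac12\|AT'\|^2-O\big(r^{-3/2}e^{-9H/20}\big)\|T_M\|^2 .
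\]
Here $r^{-3/2}e^{-9H/20}\leq e^{-3H_0/8}$. By (\ref{cheb}) and $\|AT_M\|=\|T_M\|$, for large $H_0$ we obtain
\[
\int_{\mathfrak G^+(r)}|T_{-M}|^2d\xi\geq\tfrac14\|T_M\|^2 .
\]
So $I_2(M)\geq\frac1{80}H\|T_M\|^2$, contrary to Lemma \ref{select}. Thus (\ref{escape}) is impossible, and Lemma \ref{dichotomy} completes the proof.
\end{proof}

\section{Complexification}
Let $\Xi=\{(z,w):\im z>0>\im w\}$, and embed $\HH$ in it by $z\mapsto(z,\bar z)$. The Poisson kernel extends to
\[
P(z,w;x)=\frac1{2i}\Big(\frac1{w-x}-\frac1{z-x}\Big),
\]
which has positive real part. As in \cite{BeR}, $v_p=\pi^{-1/2}P(p;\cdot)^s$ is a smooth vector depending holomorphically on $p\in\Xi$. It satisfies $g\cdot v_p=v_{gp}$ and $v_{(i,-i)}=e_0$. So $\phi(p)=Jv_p(1)$ extends $\phi$ holomorphically to $\Xi$, and
\begin{equation}\label{pde}
(z-w)^2\partial_z\partial_w\phi=(\tfrac14+\tau^2)\phi .
\end{equation}
Define a $G$-invariant function $\rho:\Xi\to[0,\pi/2)$ by
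\[
\sin\rho=\Big|\frac{z-\bar w}{z-w}\Big| .
\]
It vanishes exactly on $\HH$ and is smooth elsewhere. There its complex derivatives are
\begin{equation}\label{rho}
2\rho_z=\frac{(\bar w-w)\tan\rho}{(z-\bar w)(z-w)},\qquad 2\rho_w=\frac{(\bar z-z)\tan\rho}{(\bar z-w)(z-w)} .
\end{equation}
Since $(\bar w-w)(\bar z-z)=|z-w|^2-|z-\bar w|^2$, it follows that
\begin{equation}\label{eikonal}
4(z-w)^2\rho_z\rho_w=1 .
\end{equation}

\begin{lem}\label{growth}
On compact subsets of $\Xi$ we have $\phi\ll\tau^2e^{\tau\rho}$. For every nonempty open $\mathcal V\subset\Xi$ and large $\tau$, we have $\sup_{\mathcal V}|\phi|e^{-\tau\rho}\gg_{\mathcal V}\tau^{-1/4}$.
\end{lem}
\begin{proof}
Every point of $\Xi$ is a $G$-translate of some $p_\theta=(ie^{i\theta},-ie^{i\theta})$ with $0\leq\theta<\pi/2$, and $\rho(p_\theta)=\theta$. We have
\[
P(p_\theta;x)=\frac1{e^{i\theta}+e^{-i\theta}x^2},\qquad-\arg P(p_\theta;x)=\arctan\Big(\frac{1-x^2}{1+x^2}\tan\theta\Big)\leq\theta .
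\]
So $v_p$ and its derivatives of order at most two under $G$ have norm $O(\tau^2e^{\tau\rho(p)})$, locally uniformly in $p$. The Sobolev inequality on $G$ gives the upper bound.

For fixed $\theta>0$, the function $-\arg P$ attains its maximum only at $x=0$, and this maximum is nondegenerate. Hence $\|v_{p_\theta}\|\asymp\tau^{-1/4}e^{\tau\theta}$. Also $|Wv_{p_\theta}|\ll\tau\min(1,|x|)|v_{p_\theta}|$ by direct computation. So the vectors $v_{p_\theta}/\|v_{p_\theta}\|$ are concentrated. Choose $\theta>0$ and a small open set $U\subset G$ with $Up_\theta\subset\mathcal V$. Since $\phi(gp_\theta)=Jv_{p_\theta}(g)$, Theorem \ref{support} gives $\int_U|\phi(gp_\theta)|^2dg\gg\|v_{p_\theta}\|^2$.
\end{proof}

By Cauchy's estimates at scale $1/\tau$, on compact subsets of $\HH$ we have
\begin{equation}\label{deriv}
\phi\ll\tau^2,\qquad\nabla\phi\ll\tau^3,\qquad\nabla^2\phi\ll\tau^4 .
\end{equation}

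Now let $\gamma$ be an analytic segment. Fix a thin open rectangle $\mathcal D\supset[0,\ell]$, symmetric about $\R$. We require that near its closure $\gamma$ be holomorphic with values in $\HH$, and that $\gamma'(t)$ and $(\gamma(t)-\gamma(\bar t))/(t-\bar t)$ not vanish there. Put $\gamma^*(t)=\overline{\gamma(\bar t)}$ and
\[
F(t)=\phi(\gamma(t),\gamma^*(t)),\qquad R(t)=\rho(\gamma(t),\gamma^*(t)).
\]
Then $F$ is the holomorphic extension of $\phi\circ\gamma$. The following criterion is that of \cite{TZ1,J}.

\begin{lem}\label{key}
Let $m=\max_\gamma|\phi|$. Then $\|\phi\|^2_{L^2(\gamma)}\gg_\gamma\tau^{-3}m^3$. If $m\geq e^{-B\tau}$, then $F$ has $O_{\gamma,B}(\tau)$ zeros in $[0,\ell]$.
\end{lem}
\begin{proof}
The first claim follows from (\ref{deriv}). For the second, note that $|F|\leq e^{C\tau}$ on $\mathcal D$, and that the Green function of $\mathcal D$ is bounded below on $[0,\ell]^2$. Apply the Poisson--Jensen formula at a point of $[0,\ell]$ where $|F|=m$.
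\end{proof}

Near any point of the complexified curve we use the holomorphic coordinates $(t,u)$ given by $(z,w)=(\gamma(t+u),\gamma^*(t-u))$. The curve is $u=0$. With $V=4\gamma'(t+u)\gamma^{*\prime}(t-u)/(z-w)^2$, equations (\ref{pde}) and (\ref{eikonal}) become
\begin{equation}\label{wave}
(\partial_t^2-\partial_u^2)\phi=(\tfrac14+\tau^2)V\phi,\qquad4(\rho_t^2-\rho_u^2)=V .
\end{equation}

\section{Non-geodesic segment}\label{sec:curved}
In this section $\gamma$ is not a geodesic segment.

\begin{lem}\label{transverse}
We have $\rho_u(t,0)\neq0$ for a dense set of $t\in\mathcal D\setminus\R$.
\end{lem}
\begin{proof}
The hyperbolic metric pulls back under $\gamma$ to $\lambda(t)|dt|$, where $\lambda=|\gamma'|/\im\gamma$. We have $\rho_u=\gamma'\rho_z-\gamma^{*\prime}\rho_w$, and $|\rho_z|\im z=|\rho_w|\im\bar w$ by (\ref{rho}). So $\rho_u(t,0)=0$ implies $\lambda(t)=\lambda(\bar t)$. If this held on an open set, it would hold on all of $\mathcal D$ by analyticity. Then $t\mapsto\bar t$ would be an isometry, and its fixed line would be a geodesic.
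\end{proof}

\begin{lem}\label{trace}
For every closed disc $\mathcal B\subset\mathcal D$, we have $\sup_{\mathcal B}|F|e^{-\tau R}\geq e^{-o(\tau)}$.
\end{lem}
\begin{proof}
Choose a nonreal $t_0$ in the interior of $\mathcal B$ as in Lemma \ref{transverse}. Put $\alpha=2\rho_t(t_0,0)$ and $\beta=2\rho_u(t_0,0)\neq0$. Let $\phi_j$ be a sequence of eigenfunctions with $\tau_j\to\infty$. On a small closed bidisc centered at $(t_0,0)$, let the function
\[
|\phi_j(t,u)|\exp\big(-\tau_j(\rho(t,u)+|\beta||u|+|t-t_0|^2)\big)
\]
attain its maximum at $(t_j,u_j)$. The lower bound of Lemma \ref{growth}, applied in arbitrarily small neighborhoods of $(t_0,0)$, shows that this maximum is at least $e^{-o(\tau_j)}$. The upper bound then forces $(t_j,u_j)\to(t_0,0)$.

Consider the holomorphic functions
\[
\Phi_j(x,y)=\frac{\phi_j(t_j+x/\tau_j,\ u_j+y/\tau_j)}{\phi_j(t_j,u_j)}\,e^{-\alpha x-\beta y}.
\]
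By maximality and Taylor's formula for $\rho$, we have, locally uniformly on $\mathbb C^2$,
\begin{equation}\label{blowup}
|\Phi_j(x,y)|\leq\exp\big(|\beta|\,(|\tau_ju_j+y|-|\tau_ju_j|)+o(1)\big).
\end{equation}
So the $\Phi_j$ form a normal family. Any limit $\Phi$ is entire, with $\Phi(0,0)=1$ and $|\Phi|\leq e^{|\beta||y|}$. By Liouville's theorem $\Phi$ does not depend on $x$. By (\ref{wave}),
\[
\big((\partial_x+\alpha)^2-(\partial_y+\beta)^2\big)\Phi=(\alpha^2-\beta^2)\Phi,
\]
so $\Phi=c_1+c_2e^{-2\beta y}$. The growth bound forces $c_2=0$. Hence $\Phi_j\to1$ locally uniformly.

Suppose that $|\tau_ju_j|\geq c>0$ along a subsequence. Then (\ref{blowup}) at $y=-cu_j/|u_j|$ gives $1\leq e^{-c|\beta|}$, which is false. So $\tau_ju_j\to0$, and $\Phi_j(0,-\tau_ju_j)\to1$. We conclude that
\[
|\phi_j(t_j,0)|e^{-\tau_jR(t_j)}\sim|\phi_j(t_j,u_j)|e^{-\tau_j\rho(t_j,u_j)}\geq e^{-o(\tau_j)}.\qedhere
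\]
\end{proof}

\begin{thm}\label{zeros}
As $\tau\to\infty$, we have $\tau^{-1}\log|F|\to R$ in $L^1_{\mathrm{loc}}(\mathcal D)$. Consequently the counting measure of the zeros of $F$, divided by $\tau$, converges weakly to $\frac1{2\pi}\Delta R$, where $\Delta$ is the Euclidean Laplacian.
\end{thm}
\begin{proof}
The functions $\tau^{-1}\log|F|$ are subharmonic and at most $R+o(1)$. By Lemma \ref{trace}, no subsequence tends to $-\infty$ locally uniformly. By the compactness theorem for subharmonic functions and Hartogs' lemma \cite[Theorem 4.1.9]{Ho}, every sequence has a subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic function $v\leq R$, and for each closed disc $\mathcal B$,
\[
\max_{\mathcal B}(v-R)\geq\limsup\ \sup_{\mathcal B}\,(\tau^{-1}\log|F|-R)\geq0 .
\]
So the set $\{v\geq R\}$ is dense. It is closed because $v$ is upper semicontinuous. Hence $v=R$.
\end{proof}

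\begin{proof}[Proof of Theorem \ref{curved}]
Since $\gamma$ has unit speed, the definition of $\rho$ shows that $R(t)$ is $|\im t|$ times a smooth function equal to $1$ on the real axis. So $\frac1{2\pi}\Delta R$ is the sum of $\frac1\pi$ times the length measure on $\R\cap\mathcal D$ and a measure with bounded density. By Theorem \ref{zeros}, for small $\delta>0$ the number of zeros of $F$ within distance $\delta$ of $[0,\ell]$ is
\[
\Big(\frac\ell\pi+O(\delta)+o(1)\Big)\tau .
\]
This proves the bound for $|N(\phi)\cap\gamma|$.

Suppose that $\max_\gamma|\phi|\leq e^{-c\tau}$ along a sequence, with $c>0$. By the two constants theorem, $|F|\leq e^{-c\tau/2}$ on a fixed disc around $\ell/2$. This contradicts Lemma \ref{trace}, since $R\geq0$. The bound for $\|\phi\|_{L^2(\gamma)}$ now follows from Lemma \ref{key}.
\end{proof}

\section{Geodesic segment}
After conjugating $\Gamma$, we may assume that $\gamma(t)=ie^t$ and $\sigma z=-\bar z$. The reflection extends to $\Xi$ as $(z,w)\mapsto(-w,-z)$, which is $u\mapsto-u$ in our coordinates. Along a sequence with $\tau\to\infty$, we call a quantity \emph{negligible} if it is $O(e^{-B\tau})$ for every $B$.

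\begin{lem}\label{cauchy}
Let $\psi$ run through $\sigma$-invariant holomorphic solutions of (\ref{pde}) on $\Xi$, with $\tau^{-1}\log|\psi|$ locally bounded above. If $\psi$ is negligible on $\gamma$, then it is negligible on every compact subset of $\Xi$.
\end{lem}
\begin{proof}
By the two constants theorem, $\psi(t,0)$ is negligible on a small disc $|t-\ell/2|\leq\delta$. By symmetry $\partial_u\psi(t,0)=0$. So (\ref{wave}) and d'Alembert's formula give
\[
\psi(t,u)=\frac{\psi(t+u,0)+\psi(t-u,0)}2-\frac{\frac14+\tau^2}2\int_0^u\!\!\int_{t-u+u'}^{t+u-u'}(V\psi)(t',u')\,dt'\,du',
\]
with integration along straight segments. Let $m(r)$ be the maximum of $|\psi|$ on the set where $|t-\ell/2|+|u|\leq\delta$ and $|u|\leq r$. Then
\[
m(r)\leq m(0)+C^2\tau^2\int_0^r(r-r')m(r')\,dr',
\]
and so $m(\delta)\leq m(0)\cosh(C\tau\delta)$. Thus the subharmonic functions $\tau^{-1}\log|\psi|$ tend to $-\infty$ uniformly on an open subset of the connected set $\Xi$. By \cite[Theorem 4.1.9]{Ho}, they do so on every compact subset.
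\end{proof}

\subsection{Discrete reflection group}
Suppose that $\Lambda$ is discrete. Then $\Gamma$ has finite index in $\Lambda$, so it contains a normal subgroup $\Gamma'$ of $\Lambda$ of finite index. The function $\psi=\phi+\phi\circ\sigma$ is square integrable on $Y'=\Gamma'\backslash\HH$, is $\sigma$-invariant, and equals $2\phi$ on $\gamma$.

If $\phi$ does not vanish on $\gamma$, then $\psi/\|\psi\|_{L^2(Y')}$ is an eigenfunction on $Y'$. By Lemma \ref{growth} for $Y'$ and Lemma \ref{cauchy}, no sequence of such eigenfunctions is negligible on $\gamma$. Hence, for some $B$ and all large $\tau$,
\begin{equation}\label{even}
\max_\gamma|\psi|\geq e^{-B\tau}\|\psi\|_{L^2(Y')}.
\end{equation}
Lemma \ref{key} for $Y'$ now gives $|N(\phi)\cap\gamma|\ll\tau$.

Let $\Pi$ be the average over $\Gamma/\Gamma'$. The operator $\Pi(1+\sigma)^2\Pi$ on $L^2(Y')$ is nonnegative and preserves the eigenspaces of $Y$. It lies in the group algebra of the finite group $\Lambda/\Gamma'$, so its spectrum is finite. If no eigenfunction with parameter $\tau$ vanishes on $\gamma$, the operator is injective on that eigenspace. Then $\|\psi\|_{L^2(Y')}\gg1$, uniformly in $\tau$. By (\ref{even}) and Lemma \ref{key}, $\gamma$ is good unless eigenfunctions with arbitrarily large $\tau$ vanish on it.

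If $Y$ is compact, consider the functions which transform under $\Lambda$ by the orientation character. They form an infinite-dimensional subspace of $L^2(Y)$ spanned by eigenvectors of $\triangle$, all of which vanish on $\gamma$. This proves the second part of Theorem \ref{geodesic}.

\subsection{Dense reflection group}
Suppose that $\Lambda$ is not discrete. By the Borel density theorem, $\Gamma$ acts irreducibly on the Lie algebra of $G$. The closure of $\Lambda^+=\Lambda\cap G$ has a nonzero $\Gamma$-invariant Lie algebra, so $\Lambda^+$ is dense in $G$.

Assume that $\gamma$ is not good. By Lemma \ref{key}, some sequence of eigenfunctions $\phi$ is negligible on $\gamma$. By Lemma \ref{cauchy}, $\phi+\phi\circ\sigma$ is negligible on compact sets. Each $h\in\Lambda^+$ is a product of elements of $\Gamma$ and an even number of copies of $\sigma$. So for fixed $h\in\Lambda^+$, the difference $\phi\circ h-\phi$ is negligible on compact sets. We now produce such elements very close to the identity, at polynomial cost.

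By density, $\Lambda^+$ contains a rotation $h_*$, about some point $o$, through an angle $\vartheta$ with $\frac18<\sin(\vartheta/2)<\frac16$. It also contains a conjugate $h_0$ of $h_*$ whose center is at a small distance $r_0>0$ from $o$. Define
\[
h_{m+1}=h_mh_*h_m^{-1}.
\]
This is the rotation through $\vartheta$ about $h_mo$. Let $r_m$ be the distance from $o$ to the center of $h_m$. Then $\sinh(r_{m+1}/2)=\sin(\vartheta/2)\sinh r_m$, so $r_m/5\leq r_{m+1}\leq r_m/2$.

Fix any radius $d>0$, and put
\[
\epsilon_m=\sup_{B(o,d+r_m)}|\phi\circ h_m-\phi|,\qquad\epsilon_*=\sup_{B(o,d+r_0)}|\phi\circ h_*-\phi| .
\]
The map $h_m^{-1}$ moves $o$ by $r_{m+1}$. So it sends $B(o,d+r_{m+1})$ into $B(o,d+r_m)$, a ball which $h_*$ preserves. Hence $\epsilon_{m+1}\leq2\epsilon_m+\epsilon_*$, and $\epsilon_m\leq2^m(\epsilon_0+\epsilon_*)$.

Choose $m\ll\log\tau$ with $r_m\asymp\tau^{-10}$. Then $\epsilon_m$ is negligible. The element $h_mh_*^{-1}$ is within $O(r_m)$ of the identity and moves $o$ by $r_{m+1}$. So it equals $\exp(\delta Z)$, where $\delta\asymp\tau^{-10}$ and $Z$ is a unit vector of the Lie algebra, which we view as a Killing field on $\HH$. By Taylor's formula and (\ref{deriv}), $Z\phi\ll\tau^{-6}$ on $B(o,d)$. Since $Z$ does not depend on $d$, this holds on every compact set.

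By $\Gamma$-invariance, the same bound holds for $\mathrm{Ad}(g)Z$, for each fixed $g\in\Gamma$. Along a subsequence $Z$ converges, and by irreducibility three such conjugates of the limit form a basis of the Lie algebra. Therefore $\nabla\phi\ll\tau^{-6}$ on compact sets. For any $b\in C_c^\infty(\HH)$ we get
\[
(\tfrac14+\tau^2)\int b\,\phi^2\,dA=\int\nabla\phi\cdot\nabla(b\phi)\,dA\to0,
\]
which contradicts Theorem \ref{mass}. So $\gamma$ is good, and Theorem \ref{geodesic} is proved. By Lemma \ref{key}, $|N(\phi)\cap\gamma|\ll\tau$ in this case as well.

\begin{proof}[Proof of Theorem \ref{main}]
For large $\tau$, the bound follows from Theorem \ref{curved} and the two cases above. For bounded $\tau$, the functions $F$ lie in a finite-dimensional space of holomorphic functions on $\mathcal D$. By compactness and Hurwitz's theorem, the nonzero elements of this space have a bounded number of zeros in $[0,\ell]$.
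\end{proof}

\end{document}
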